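\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb,enumerate,parskip}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Qab}{\mathbb{Q}^{\mathrm{ab}}}
\newcommand{\Zhat}{\widehat{\mathbb{Z}}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\res}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\fr}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lcm}{lcm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
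\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title[The torsion field of the Fermat Jacobians]{The torsion field of the Fermat Jacobians and the metabelian Galois action}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the torsion points of the Jacobians of all Fermat curves generate the field obtained from $\Qab$ by adjoining all radicals of its real elements. In particular, this field contains every abelian extension of every imaginary quadratic field. We deduce the kernel of the Galois action on the maximal metabelian quotient of the profinite fundamental group of $\PP^1-\{0,1,\infty\}$.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines which number fields can be obtained from torsion points on Jacobians of Fermat curves. For $N\geq 3$, let $X_N\subset \PP^2_{\Q}$ be the curve
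\[x^N+y^N=z^N,\]
and let $J_N$ be its Jacobian. Regard $\Qbar$ as a subfield of $\C$, and write $\rho$ for complex conjugation. The \emph{Fermat torsion field} is
\[\Omega=\Q\big(J_N[M] \ : \ N\geq 3,\ M\geq 1\big).\]
By the Weil pairing, $\Omega$ contains the field $\Qab$ generated by all roots of unity.

Weil \cite{Weil49,Weil52} showed that Frobenius elements act on $J_N$ through Jacobi sums, and that these sums are Hecke characters of $K_N=\Q(\mu_N)$. Thus $\Omega/\Qab$ is abelian, so it is generated by radicals. The problem is to say which ones.

The answer is known when the degree and the order of the torsion are powers of a single prime $p$. Greenberg \cite{Greenberg} and Anderson \cite{And87} described the $p$-torsion in degree $p$ by $p$th roots of cyclotomic units. Ihara \cite{Ihara86} encoded the whole $p$-power tower in a power series. Its coefficients are Kummer characters of cyclotomic $p$-units, by work of Anderson \cite{And89}, Coleman \cite{Coleman}, and Ihara, Kaneko and Yukinari \cite{IKY}.

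For general $N$ and $M$, the Galois action is given by Anderson's adelic beta function, which is a ratio of values of his hyperadelic gamma function \cite{And89}. Anderson expresses the logarithmic derivative of the gamma function through the Kummer characters of the numbers $1-\zeta$, with $\zeta$ a root of unity. This does not identify $\Omega$, because the logarithmic derivative loses information: if $\ell\nmid N$, then the ring $\Z_\ell[\mu_N]$ has no non-zero differentials over $\Z_\ell$. To our knowledge, the field $\Omega$ has not been determined before.

We show that the numbers $1-\zeta$ account for only a small part of $\Omega$. Let
\[\mathcal{R}=\Qab\big(\sqrt[n]{\alpha}\ :\ \alpha\in \Qab\cap\R,\ n\geq 1\big).\]
Our first main result is an analogue of the Kronecker--Weber theorem.

\begin{theorem}\label{Tintro1} (see Theorem~\ref{Tmain})
The Fermat torsion field is $\Omega=\mathcal{R}$. For a finite Galois extension $L/\Q$, the following are equivalent:
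\begin{enumerate}
\item $L\subset \Q(J_N[N])$ for some $N\geq 3$;
\item $\rho\sigma\rho=\sigma^{-1}$ for all $\sigma$ in the commutator subgroup of $\Gal(L/\Q)$;
\item $L\subset\mathcal{R}$;
\item for some $N\geq 3$, all but finitely many of the primes $q\equiv 1 \bmod N$ whose Jacobi sums \eqref{Ejacobi} of level $N$ are all congruent to $1$ modulo $N$ split completely in $L$.
\end{enumerate}
\end{theorem}

The inclusion $\Omega\subset\mathcal{R}$ is the easy half, and is proved in Section~\ref{Sreview}. The reverse inclusion follows from our second main result. It computes the power residue symbols of an arbitrary element of the real field $K_m^+=K_m\cap\R$ from Jacobi sums.

\begin{theorem}\label{Tintro2} (see Theorem~\ref{Texplicit})
Let $p$ be any prime and let $m\geq 3$ be a multiple of $p$. There is a computable integer $t=t(m,p)\geq 0$ with the following property. Let $S$ be a finite set of primes containing $p$, let $k\geq 1$, and put
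\[N=\lcm(m,p^{k+t}),\qquad M=p^{k+t+2}\prod_{\ell\in S,\ \ell\neq p}\ell .\]
Then every $S$-unit of $K_m^+$ is a $p^k$th power in $K_N(J_N[M])$.
\end{theorem}

The proof has two steps. In Section~\ref{Sformula}, we apply Hilbert reciprocity to a number $\alpha\in K_m^+$ and a Jacobi sum of level $N=mp^i$. This produces a root of $\alpha^{\Theta}$, where $\Theta$ is a twisted Stickelberger element. In Section~\ref{Snonvanishing}, we keep $\alpha$ fixed and let $i$ grow. The elements $\Theta$ converge, and their limits are governed by values of $p$-adic $L$-functions at $s=1$. By a theorem of Brumer \cite{Brumer}, these values are non-zero. So passing from $\alpha^{\Theta}$ back to $\alpha$ costs a fixed power $p^t$, while the order of the available root is unbounded. No hypothesis on class numbers, such as Vandiver's conjecture, is needed.

The ingredients are classical. The link between Jacobi sums and power residues goes back to Eisenstein, and reciprocity laws are applied to Jacobi sums in \cite{Iwasawa} and \cite{Coleman}. Twisted Stickelberger elements were used by Gras \cite{Gras} and Oriat \cite{Oriat} to annihilate class groups of real fields. What we add is their use, in the limit over $N$, on arbitrary radicands and on torsion at primes not dividing the degree.

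Section~\ref{Sfield} contains applications to class fields. Every abelian extension of an imaginary quadratic field lies in some $\Q(J_N[N])$, and so every singular modulus does. More generally, $\Omega$ contains the fields of moduli, at all levels, of all CM abelian varieties with abelian reflex field (Corollary~\ref{Ccm}). For comparison, Wei \cite{Wei} determined the extension of a CM field generated by all CM points; over cyclotomic fields, the Fermat curves alone go as far as all CM abelian varieties. On the other hand, $\Omega$ contains no totally real $S_3$-extension of $\Q$.

Finally, we explain the meaning of $\Omega$ for the profinite fundamental group $\pi$ of $\PP^1_{\Qbar}-\{0,1,\infty\}$. By Belyi's theorem, $G_{\Q}=\Gal(\Qbar/\Q)$ acts faithfully on $\pi$. A basic problem is to find the field cut out by the action on a given characteristic quotient of $\pi$; see \cite{IharaICM}. For $\pi^{\ab}$ it is $\Qab$. For the maximal pro-$p$ quotient, Anderson and Ihara \cite{AI} showed that it is generated by higher circular $p$-units. In Section~\ref{Smetabelian}, we solve the problem for the maximal metabelian quotient $\pi/\pi''$ by proving that
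\[\ker\big(G_{\Q}\to\Out(\pi/\pi'')\big)=\Gal(\Qbar/\mathcal{R}).\]
The same group is the kernel of the adelic beta function on $\Gal(\Qbar/\Qab)$.

\section{Review of Jacobi sums and an upper bound}\label{Sreview}

For a subfield $E\subset\Qbar$, write $G_E=\Gal(\Qbar/E)$. For $a$ prime to $N$, let $\sigma_a\in\Gal(K_N/\Q)$ raise the elements of $\mu_N$ to the $a$th power. Let $\fr{y}=y-\lfloor y\rfloor$.

We use the Chebotarev density theorem in the form due to Bauer: if $E$ and $L$ are finite Galois extensions of $\Q$, and all but finitely many of the primes which split completely in $E$ also split completely in $L$, then $L\subset E$ \cite[VII.13]{Neukirch}.

\subsection{Jacobi sums and Frobenius}

Let $q\equiv 1\bmod N$ be a prime and let $\fq$ be a prime of $K_N$ above $q$. Define a character $\chi:\F_q^\times\to\mu_N$ by $\chi(u)\equiv u^{-(q-1)/N}\bmod\fq$. Call $(r,s)\in(\Z/N)^2$ \emph{admissible} if $r$, $s$ and $r+s$ are non-zero. The \emph{Jacobi sums of level $N$} are
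\begin{equation}\label{Ejacobi}
j_{r,s}(\fq)=-\sum_{u\in\F_q-\{0,1\}}\chi(u)^r\chi(1-u)^s\in\Z[\mu_N],\qquad (r,s)\text{ admissible}.
\end{equation}
By \cite{Weil49}, they are the eigenvalues of the Frobenius endomorphism of $J_N$ modulo $q$, and $j_{r,s}(\fq)j_{-r,-s}(\fq)=q$. In particular, they are units at all primes not above $q$. We recall Stickelberger's factorization, with its proof, in order to fix conventions.

\begin{lemma}\label{Lstickelberger}
For $a$ prime to $N$,
\[\ord_{\sigma_a^{-1}\fq}\, j_{r,s}(\fq)=\fr{\frac{ar}{N}}+\fr{\frac{as}{N}}-\fr{\frac{a(r+s)}{N}}.\]
\end{lemma}

\begin{proof}
Since $\sigma_a j_{r,s}=j_{ar,as}$, we may assume that $a=1$ and $0<r,s<N$. Put $f=(q-1)/N$. Then
\[j_{r,s}\equiv-\sum_{u\in\F_q}u^{(N-r)f}(1-u)^{(N-s)f}\bmod\fq.\]
If $r+s>N$, the summand is a polynomial of degree less than $q-1$, so $\fq\mid j_{r,s}$. If $r+s<N$, the same argument gives $\fq\mid j_{-r,-s}$. The result follows because $\ord_{\fq}(j_{r,s}j_{-r,-s})=1$.
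\end{proof}

\begin{definition}
Let $P(N,M)$ be the set of primes $q\equiv1\bmod N$, not dividing $M$, such that $j_{r,s}(\fq)\equiv 1\bmod M$ for all admissible $(r,s)$.
\end{definition}

The set of Jacobi sums of level $N$ does not depend on the choice of $\fq$ above $q$. If $N\mid N'$ and $q\equiv 1\bmod N'$, then it is contained in the set of Jacobi sums of level $N'$. Therefore
\begin{equation}\label{Enested}
P(N',M')\subset P(N,M)\quad\text{if } N\mid N' \text{ and } M\mid M'.
\end{equation}

\begin{lemma}\label{Lsplit}
If a prime $q\nmid NM$ splits completely in $K_N(J_N[M])$, then $q\in P(N,M)$.
\end{lemma}

\begin{proof}
We have $q\equiv 1\bmod N$, and $J_N$ has good reduction at $q$. The Frobenius endomorphism $\mathrm{Fr}$ of the reduction is the identity on the $M$-torsion. Hence $\mathrm{Fr}-1=M\phi$ for an endomorphism $\phi$. The numbers $(j_{r,s}(\fq)-1)/M$ are eigenvalues of $\phi$, so they are algebraic integers.
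\end{proof}

\subsection{The action of complex conjugation}

Let $E/k$ be a Galois extension of subfields of $\Qbar$. We say that $E/k$ is \emph{inverted by $\rho$} if $\rho$ preserves both fields and $\rho\sigma\rho=\sigma^{-1}$ for all $\sigma\in\Gal(E/k)$. Such an extension is abelian, because inversion is an automorphism of its Galois group.

\begin{lemma}\label{Lradical}
Suppose that $E/k$ is inverted by $\rho$, that $k\not\subset\R$, and that $k$ contains the values of all continuous characters of $\Gal(E/k)$. If $\phi$ is such a character, of order $n$, then the fixed field of $\ker\phi$ is $k(\sqrt[n]{\alpha})$ for some non-zero $\alpha\in k\cap\R$.
\end{lemma}

\begin{proof}
By Kummer theory, there is a non-zero $w\in E$ with $\sigma w=\phi(\sigma)w$ for all $\sigma$. Then
\[\sigma\bar w=\rho\big((\rho\sigma\rho)w\big)=\rho\big(\phi(\sigma)^{-1}w\big)=\phi(\sigma)\bar w.\]
Choose a non-zero $\delta\in k$ with $\bar\delta=-\delta$. The numbers $w+\bar w$ and $\delta(w-\bar w)$ are real, and $\Gal(E/k)$ acts on both through $\phi$. At least one of them is non-zero. Take $\alpha$ to be its $n$th power.
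\end{proof}

The group $\mu_N\times\mu_N$ acts on $X_N$ by scaling $x$ and $y$. Index its $\Qbar_\ell$-valued characters by $(\Z/N)^2$. Then $V=H^1(X_{N,\Qbar},\Qbar_\ell)$ is the direct sum of one-dimensional eigenspaces $V_{r,s}$, one for each admissible $(r,s)$; see, for example, Rohrlich's appendix to \cite{Gross}.

\begin{proposition}\label{Pupper}
The extension $\Omega/\Qab$ is inverted by $\rho$. Consequently, $\Omega\subset\mathcal{R}$.
\end{proposition}

\begin{proof}
Let $\sigma\in G_{\Qab}$. It commutes with $\mu_N\times\mu_N$, so it acts on $V_{r,s}$ by a scalar $c_{r,s}$. The cup product pairs $V_{r,s}$ perfectly with $V_{-r,-s}$, and $\sigma$ acts trivially on its target $\Qbar_\ell(-1)$. Thus $c_{r,s}c_{-r,-s}=1$.

Since $\rho$ acts on $\mu_N\times\mu_N$ by inversion, it exchanges $V_{r,s}$ and $V_{-r,-s}$. So $\rho\sigma\rho$ acts on $V_{r,s}$ by $c_{-r,-s}=c_{r,s}^{-1}$. Hence $\rho\sigma\rho=\sigma^{-1}$ on $V$, and therefore on the $\ell$-adic Tate module of $J_N$. As $N$ and $\ell$ are arbitrary, this proves the first claim. The second follows from Lemma~\ref{Lradical}.
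\end{proof}

\section{Explicit formula for power residue symbols}\label{Sformula}

In this section and the next, fix a prime $p$ and a multiple $m\geq 3$ of $p$. Let
\[\Delta=\Gal(K_m^+/\Q)=(\Z/m)^\times/\{\pm1\},\]
and write $[a]\in\Delta$ for the restriction of $\sigma_a$. Let $D$ be the set of integers $d$ prime to $m$ with $1<d<m$. It contains $m-1$, so it is non-empty. The level $N$ will have the form $mp^i$ with $i\geq0$, so that $N$ and $m$ have the same prime factors.

\subsection{Twisted Stickelberger elements}

\begin{definition}
For $d\in D$ and $N=mp^i$, let
\[\Theta_{N,d}=\sum_{\substack{0<a<N\\ (a,m)=1}}\left\lfloor\frac{da}{N}\right\rfloor a^{-1}\,[a]\ \in\ \Z_p[\Delta].\]
\end{definition}

\begin{lemma}\label{Llimit}
As $i\to\infty$, the elements $\Theta_{mp^i,d}$ converge to an element $\theta_d\in\Z_p[\Delta]$. For each $N=mp^i$,
\[\theta_d\equiv\Theta_{N,d}\bmod N\Z_p[\Delta].\]
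\end{lemma}

\begin{proof}
It is enough to show that $\Theta_{pN,d}\equiv\Theta_{N,d}\bmod N\Z_p[\Delta]$. The indices in $\Theta_{pN,d}$ are the numbers $a+hN$, where $a$ is an index in $\Theta_{N,d}$ and $0\leq h<p$. We have $[a+hN]=[a]$ and $(a+hN)^{-1}\equiv a^{-1}\bmod N\Z_p$.

Write $dh=p\lfloor dh/p\rfloor+h'$. Since $p\nmid d$, the remainder $h'$ also runs over $0,\ldots,p-1$. Put $C=\sum_{h}\lfloor dh/p\rfloor$. By Hermite's identity,
\[\sum_{h=0}^{p-1}\left\lfloor\frac{d(a+hN)}{pN}\right\rfloor
=C+\sum_{h'=0}^{p-1}\left\lfloor\frac{da}{pN}+\frac{h'}{p}\right\rfloor
=C+\left\lfloor\frac{da}{N}\right\rfloor.\]
Thus $\Theta_{pN,d}-\Theta_{N,d}\equiv C\sum_a a^{-1}[a]$. The indices $a$ and $N-a$ are distinct and have the same class in $\Delta$, and $a^{-1}+(N-a)^{-1}\in N\Z_p$. So the last sum lies in $N\Z_p[\Delta]$.
\end{proof}

\subsection{Residue symbols from Jacobi sums}\label{SSreciprocity}

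Let $n$ be a power of $p$ dividing $N$. For a prime $v\nmid p$ of $K_N$ and a $v$-unit $\alpha$, let $\res{\alpha}{v}_n\in\mu_n$ be the $n$th power residue symbol. It satisfies
\begin{equation}\label{Eequivariant}
\res{\sigma_a\alpha}{\sigma_a v}_n=\res{\alpha}{v}_n^{a}.
\end{equation}
For every finite place $v$ of $K_N$, let $(\ ,\ )_v$ be the $n$th Hilbert symbol, normalized so that
\begin{equation}\label{Etame}
(\alpha,\beta)_v=\res{\alpha}{v}_n^{\ord_v\beta}\quad\text{if } v\nmid p \text{ and } \ord_v\alpha=0.
\end{equation}
It is trivial if either argument is an $n$th power in the completion $K_{N,v}$. Since $K_N$ has no real place, Hilbert reciprocity states that $\prod_v(\alpha,\beta)_v=1$ for all $\alpha,\beta\in K_N^\times$, where the product is over the finite places \cite[VI.8]{Neukirch}.

Let $S$ be a finite set of rational primes containing $p$, and let $U_S$ be the group of $S$-units of $K_m^+$. The quotient $U_S/U_S^n$ is a $\Z_p[\Delta]$-module. So $\alpha^\lambda$ is defined up to $n$th powers for $\alpha\in U_S$ and $\lambda\in\Z_p[\Delta]$. We write $v\mid S$ if $v$ lies above a prime in $S$.

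Let $q\equiv 1\bmod N$ be a prime, and let $\fq$ be a prime of $K_N$ above it. For $d\in D$, define
\[j_d(\fq)=\prod_{s=1}^{d-1}j_{1,s}(\fq).\]
All the pairs $(1,s)$ here are admissible, because $d<N$.

\begin{proposition}\label{Preciprocity}
If $q\notin S$, then for all $\alpha\in U_S$ and $d\in D$,
\[\res{\alpha^{\theta_d}}{\fq}_n=\prod_{v\mid S}\big(\alpha,\,j_d(\fq)\big)_v^{-1}.\]
\end{proposition}

\begin{proof}
The primes of $K_N$ above $q$ are the $\sigma_a^{-1}\fq$ with $0<a<N$ and $(a,m)=1$, and these are distinct. Summing Lemma~\ref{Lstickelberger} over $s$ gives
\[\ord_{\sigma_a^{-1}\fq}\,j_d(\fq)=d\fr{\frac aN}-\fr{\frac{da}{N}}=\left\lfloor\frac{da}{N}\right\rfloor.\]
By \eqref{Etame} and \eqref{Eequivariant},
\[\prod_{v\mid q}\big(\alpha,j_d(\fq)\big)_v
=\prod_a\res{\alpha}{\sigma_a^{-1}\fq}_n^{\lfloor da/N\rfloor}
=\prod_a\res{\sigma_a\alpha}{\fq}_n^{a^{-1}\lfloor da/N\rfloor}
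=\res{\alpha^{\Theta_{N,d}}}{\fq}_n.\]
Since $n\mid N$, Lemma~\ref{Llimit} allows us to replace $\Theta_{N,d}$ by $\theta_d$.

At a place not above $S\cup\{q\}$, both $\alpha$ and $j_d(\fq)$ are units, so the Hilbert symbol is trivial by \eqref{Etame}. The formula now follows from Hilbert reciprocity.
\end{proof}

\section{Non-vanishing for all primes}\label{Snonvanishing}

In order to recover the residue symbol of $\alpha$ from Proposition~\ref{Preciprocity}, we show that the elements $\theta_d$ generate an ideal of finite index in $\Z_p[\Delta]$.

\subsection{The character values of $\theta_d$}

Let $\psi:\Delta\to\Qbar_p^\times$ be a character. Regard it as an even Dirichlet character modulo $m$, and let $\psi_0$ be the associated primitive character. We need three facts about the Kubota--Leopoldt function $L_p(s,\psi_0)$.
\begin{enumerate}[(i)]
\item If $w$ is a positive multiple of $2(p-1)$, then
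\[L_p(1-w,\psi_0)=-\big(1-\psi_0(p)p^{w-1}\big)\frac{B_{w,\psi_0}}{w},\]
where $B_{w,\psi_0}$ is the generalized Bernoulli number.
\item If $\psi\neq1$, then $L_p(s,\psi_0)$ is analytic on $\Z_p$. If $\psi=1$, it has a simple pole at $s=1$ with residue $1-1/p$.
\item If $\psi\neq 1$, then $L_p(1,\psi_0)\neq0$.
\end{enumerate}
For (i) and (ii), see \cite[Theorem 5.11]{Washington}. Fact (iii) comes from Brumer's proof of Leopoldt's conjecture for abelian fields \cite{Brumer}; see \cite[Section 5.5]{Washington}.

The next computation is a form of the standard construction of $L_p$ from Stickelberger elements. We include it because $\psi$ may be imprimitive.

\begin{proposition}\label{Pvalues}
Let $d\in D$ and put $e(\psi)=\prod_{\ell\mid m,\ \ell\neq p}(1-\psi_0(\ell)/\ell)$. Then
\[\psi(\theta_d)=
\begin{cases}
-d\,\big(1-\psi(d)^{-1}\big)\,e(\psi)\,L_p(1,\psi_0), & \text{if }\psi\neq1,\\[2pt]
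d\,(1-1/p)\,e(\psi)\,\log_p d, & \text{if }\psi=1.
\end{cases}\]
\end{proposition}

\begin{proof}
Let $w=2(p-1)p^h$ with $h\geq 0$. For $N=mp^i$, set
\[A_N=\sum_{0<a<N}\psi(a)a^w,\qquad T_N=\sum_{0<a<N}\left\lfloor\frac{da}{N}\right\rfloor\psi(a)a^{w-1}.\]
We argue as in Voronoi's congruence. For $a$ prime to $m$, let $b=da-N\lfloor da/N\rfloor$. The map $a\mapsto b$ permutes the reduced residues modulo $N$. Also $\psi(a)=\psi(d)^{-1}\psi(b)$, and
\[b^w\equiv(da)^w-wN\left\lfloor\frac{da}{N}\right\rfloor(da)^{w-1}\bmod N^2.\]
Multiplying by $\psi(a)$ and summing over $a$, we obtain
\begin{equation}\label{Evoronoi}
wNd^{w-1}T_N\equiv\big(d^w-\psi(d)^{-1}\big)A_N\bmod N^2.
\end{equation}

Fix $w$ and let $i\to\infty$. By the formula for power sums in terms of Bernoulli polynomials, $A_N/N$ converges $p$-adically to the Bernoulli number of $\psi$ as a character modulo $m$, which is
\[B_{w,\psi_0}\prod_{\ell\mid m}\big(1-\psi_0(\ell)\ell^{w-1}\big).\]
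By \eqref{Evoronoi} and (i), it follows that $T_N$ converges to
\begin{equation}\label{Elimit}
-d^{1-w}\big(d^w-\psi(d)^{-1}\big)\,L_p(1-w,\psi_0)\prod_{\ell\mid m,\ \ell\neq p}\big(1-\psi_0(\ell)\ell^{w-1}\big).
\end{equation}

For every $a$ prime to $p$, we have $a^w\equiv1\bmod p^{h+1}$. Hence $T_N\equiv\psi(\Theta_{N,d})\bmod p^{h+1}$ for all $N$. So \eqref{Elimit} is congruent to $\psi(\theta_d)$ modulo $p^{h+1}$.

Now let $h\to\infty$. Then $w\to0$ in $\Z_p$, while $d^w\to1$ and $\ell^w\to1$ for $\ell\neq p$. If $\psi\neq1$, the formula follows from the continuity in (ii). If $\psi=1$, it follows because $(d^w-1)/w\to\log_pd$ and $wL_p(1-w,\psi_0)\to-(1-1/p)$.
\end{proof}

\subsection{The exponent $t$}

\begin{corollary}\label{Cindex}
There exist an integer $t\geq0$ and elements $\lambda_d\in\Z_p[\Delta]$ such that
\begin{equation}\label{Ebezout}
\sum_{d\in D}\lambda_d\theta_d=p^t.
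\end{equation}
\end{corollary}

\begin{proof}
The ring $\Q_p[\Delta]$ is a product of fields. It therefore suffices to find, for each character $\psi$, some $d\in D$ with $\psi(\theta_d)\neq0$. The factor $e(\psi)$ is non-zero, since each $\psi_0(\ell)$ is zero or a root of unity.

If $\psi=1$, any $d\in D$ will do: we have $\log_pd\neq0$, because $d$ is a $p$-adic unit and not a root of unity. If $\psi\neq1$, choose $d\in D$ with $\psi(d)\neq1$. Then $\psi(\theta_d)\neq0$ by Proposition~\ref{Pvalues} and (iii).
\end{proof}

\begin{definition}
Let $t(m,p)$ be the least $t$ for which \eqref{Ebezout} has a solution.
\end{definition}

\begin{remark}
The integer $t(m,p)$ is computable. Every element of $1+p\Z_p[\Delta]$ is a unit, so \eqref{Ebezout} is solvable if and only if it is solvable modulo $p^{t+1}$. By Lemma~\ref{Llimit}, this is a finite problem for each $t$.
\end{remark}

\begin{example}\label{Exregular}
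Let $m=p$ be odd, and let $\omega$ be the Teichm\"uller character. Then $\Z_p[\Delta]$ is a product of copies of $\Z_p$, indexed by the characters $\omega^i$ with $i$ even and $0\leq i\leq p-3$. On the trivial character, $\theta_{p-1}$ is a unit. For $i>0$, the numbers $\omega^i(\theta_d)$ generate the same ideal as $L_p(1,\omega^i)$, as one sees by taking $d$ to be a primitive root. Since $L_p(1,\omega^i)\equiv-B_i/i\bmod p$, we have $t(p,p)=0$ exactly when $p$ is regular.
\end{example}

\begin{example}\label{Exfifteen}
Let $p=3$ and $m=15$. Then $\Delta$ is cyclic of order $4$, generated by $\tau=[2]$. The indices contributing to $\Theta_{15,2}$ are $8$, $11$, $13$ and $14$, so
\[\theta_2\equiv 2\tau^3+2\tau^2+\tau+2\equiv2(1+\tau+\tau^2+\tau^3)-\tau\bmod 3.\]
No character of $\Delta$ kills this element modulo $3$. Hence $t(15,3)=0$.
\end{example}

\section{The torsion field}\label{Sfield}

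\subsection{Proofs of the main results}

\begin{theorem}\label{Texplicit}
Let $p$ be a prime and let $m\geq3$ be a multiple of $p$. Let $t=t(m,p)$, and choose $\lambda_d$ as in \eqref{Ebezout}. Let $S$ be a finite set of primes containing $p$, and let $\alpha$ be an $S$-unit of $K_m^+$. For $k\geq1$, put
\[n=p^{k+t},\qquad N=\lcm(m,n),\qquad M=p^{2}n\prod_{\ell\in S,\ \ell\neq p}\ell.\]
\begin{enumerate}
\item If $q\notin S$ is a prime with $q\equiv1\bmod N$, and $\fq$ is a prime of $K_N$ above $q$, then
\[\res{\alpha}{\fq}_{p^k}=\prod_{d\in D}\ \prod_{v\mid S}\big(\alpha^{\lambda_d},\,j_d(\fq)\big)_v^{-1},\]
where $(\ ,\ )_v$ is the $n$th Hilbert symbol of $K_N$.
\item Every $q\in P(N,M)$ splits completely in $K_N(\alpha^{1/p^k})$.
\item The number $\alpha$ is a $p^k$th power in $K_N(J_N[M])$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) The level $N$ has the form $mp^i$ and is divisible by $n$. Apply Proposition~\ref{Preciprocity} to $\alpha^{\lambda_d}$ and multiply over $d\in D$. By \eqref{Ebezout}, the left sides multiply to
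\[\res{\alpha}{\fq}_n^{p^t}=\res{\alpha}{\fq}_{p^k}.\]

(2) Let $q\in P(N,M)$ and let $\fq$ be any prime above $q$. Then $q\notin S$, and $j=j_d(\fq)$ is congruent to $1$ modulo $M$ for each $d\in D$. We claim that $j$ is an $n$th power in $K_{N,v}$ for every $v\mid S$.

If $v\nmid p$, then $j\equiv1\bmod v$ and the claim follows from Hensel's lemma. If $v\mid p$, then $n^{-1}\log j$ is divisible by $p^2$. So $\exp(n^{-1}\log j)$ converges, and it is an $n$th root of $j$.

By the claim, all the Hilbert symbols in (1) are trivial. Thus $\alpha$ is a non-zero $p^k$th power modulo every prime of $K_N$ above $q$. Since $q\neq p$ and $q$ splits completely in $K_N$, this proves (2).

(3) By Lemma~\ref{Lsplit} and (2), every prime $q\nmid NM$ which splits completely in $K_N(J_N[M])$ also splits completely in $K_N(\alpha^{1/p^k})$, and hence in the Galois closure of that field. Now apply Bauer's theorem.
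\end{proof}

\begin{theorem}\label{Tmain}
We have $\Omega=\mathcal{R}$. For a finite Galois extension $L/\Q$, the following are equivalent:
\begin{enumerate}
\item $L\subset\Q(J_N[N])$ for some $N\geq3$;
\item $\rho\sigma\rho=\sigma^{-1}$ for all $\sigma$ in the commutator subgroup of $\Gal(L/\Q)$;
\item $L\subset\mathcal{R}$;
\item for some $N\geq3$, all but finitely many primes in $P(N,N)$ split completely in $L$.
\end{enumerate}
\end{theorem}

\begin{proof}
By the Kronecker--Weber theorem, restriction identifies $\Gal(L\Qab/\Qab)$ with the commutator subgroup of $\Gal(L/\Q)$. So (2) says that $L\Qab/\Qab$ is inverted by $\rho$. Thus (1) implies (2) by Proposition~\ref{Pupper}, and (2) implies (3) by Lemma~\ref{Lradical}.

Assume (3). The field $\mathcal{R}$ is generated over $\Qab$ by radicals of prime power order. So $L$ lies in a field generated by a cyclotomic field $K_{N_0}$ and finitely many numbers $\alpha_i^{1/p_i^{k_i}}$, where the $p_i$ are primes and the $\alpha_i$ are non-zero elements of $\Qab\cap\R$. For each $i$, choose a multiple $m_i\geq 3$ of $p_i$ with $\alpha_i\in K_{m_i}^+$, and a finite set $S_i\ni p_i$ such that $\alpha_i$ is an $S_i$-unit. Let $N_i$ and $M_i$ be the resulting integers in Theorem~\ref{Texplicit}. Let $N\geq 3$ be a common multiple of $N_0$ and all the $N_i$ and $M_i$. By \eqref{Enested} and Theorem~\ref{Texplicit}(2), every $q\in P(N,N)$ splits completely in $K_{N_0}$ and in each $K_{N_i}(\alpha_i^{1/p_i^{k_i}})$. It therefore splits completely in $L$, which proves (4).

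Assume (4). By the Weil pairing, $K_N\subset\Q(J_N[N])$. By Lemma~\ref{Lsplit}, every prime $q\nmid N$ which splits completely in $\Q(J_N[N])$ lies in $P(N,N)$. Bauer's theorem now gives (1).

Finally, $\mathcal{R}$ is Galois over $\Q$, because $\Qab\cap\R$ is. It is therefore the union of its finite Galois subextensions, and each of them lies in $\Omega$ since (3) implies (1). Together with Proposition~\ref{Pupper}, this shows that $\Omega=\mathcal{R}$.
\end{proof}

\begin{example}
The number $\alpha=4+\sqrt5$ lies in $K_{15}^+$ and is an $\{11\}$-unit. By Example~\ref{Exfifteen} and Theorem~\ref{Texplicit},
\[\sqrt[3]{4+\sqrt5}\ \in\ K_{15}(J_{15}[297]).\]
This radical is not in the field generated over $\Qab$ by all roots of all the numbers $1-\zeta$. Indeed, let $v_1,v_2$ be valuations of $\Qab$ above the two primes of $\Q(\sqrt5)$ dividing $11$, normalized by $v_i(11)=1$. They take values in $\Lambda=\frac1{10}\Z[\frac1{11}]$. The map $(\Qab)^\times\otimes\Q/\Z\to\Lambda\otimes\Q/\Z$ induced by $v_1-v_2$ kills every $(1-\zeta)\otimes\frac1n$, but it does not kill $\alpha\otimes\frac13$. The claim follows by Kummer theory.
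\end{example}

\begin{remark}
No finite set of degrees is enough to generate $\Omega$. The torsion field of $J_N$ is abelian over $K_N$, whereas $\mathcal{R}$ contains all roots of $2$ and so is not abelian over any number field.
\end{remark}

\subsection{Applications to class fields}

\begin{corollary}\label{Cquadratic}
\
\begin{enumerate}
\item Every finite abelian extension of an imaginary quadratic field is contained in $\Q(J_N[N])$ for some $N$.
\item A totally real finite Galois extension $L/\Q$ is contained in $\Omega$ if and only if the commutator subgroup of $\Gal(L/\Q)$ has exponent at most $2$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), let $L$ be the Galois closure over $\Q$ of the given extension of $K$. Then $A=\Gal(L/K)$ is abelian and $\Gal(L/\Q)=A\rtimes\langle\rho\rangle$. The commutator subgroup consists of the elements $\sigma\cdot\rho\sigma^{-1}\rho$ with $\sigma\in A$, and conjugation by $\rho$ inverts each of them. For (2), note that $\rho$ is trivial on $L$. Both claims now follow from Theorem~\ref{Tmain}.
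\end{proof}

For instance, a non-Galois cubic field lies in $\Omega$ exactly when its discriminant is negative. For a different use of Fermat Jacobians, in the class field theory of real quadratic fields, see \cite{Yalkinoglu}.

\begin{corollary}\label{Ctower}
Let $p$ be a prime. Every pro-$p$ extension of $\Q(\mu_{p^\infty})$ which is inverted by $\rho$ lies in the field generated by the torsion points of the Jacobians $J_{p^i}$. In particular, for odd $p$, this field contains the minus part of the Hilbert $p$-class field of each $\Q(\mu_{p^i})$.
\end{corollary}

\begin{proof}
By Lemma~\ref{Lradical}, the extension is generated by $p$-power roots of elements of the fields $K_m^+$, with $m\geq 3$ a power of $p$. For such $m$, the level $N$ in Theorem~\ref{Texplicit} is a power of $p$. The roots of unity are supplied by the Weil pairing.
\end{proof}

\begin{corollary}\label{Ccm}
Let $A$ be a polarized abelian variety over $\Qbar$ with complex multiplication, whose reflex field is abelian over $\Q$. Then the field of moduli of $A$, together with any level structure, is contained in $\Omega$.
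\end{corollary}

\begin{proof}
Let $K$ be a cyclotomic field containing the reflex field, and let $r$ be the reflex norm on id\`eles of $K$. It satisfies $r(s)r(\bar s)=N_{K/\Q}(s)$. By the main theorem of complex multiplication \cite[Sections 11--12]{Milne}, $G_K$ acts on the moduli points in question through $G_K^{\ab}$. The Artin symbol of an id\`ele $s$ acts through the finite part of $r(s)$, and rational scalars act trivially.

Let $\sigma\in G_{\Qab}$, and choose $s$ whose Artin symbol is the image of $\sigma$ in $G_K^{\ab}$. Then $\rho\sigma\rho$ corresponds to $\bar s$. Since $\sigma$ fixes $\Qab$, the finite part of $N_{K/\Q}(s)$ is rational. Hence $\sigma\cdot\rho\sigma\rho$ fixes the moduli points.

The field of moduli therefore lies in the largest abelian extension of $\Qab$ fixed by all the elements $\sigma\cdot\rho\sigma\rho$. That extension is inverted by $\rho$, so it lies in $\mathcal{R}=\Omega$ by Lemma~\ref{Lradical}.
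\end{proof}

\section{The metabelian fundamental group}\label{Smetabelian}

In this last section, we translate Theorem~\ref{Tmain} into statements about the fundamental group and the adelic beta function. The connection between the Fermat tower and the metabelian quotient is due to Ihara \cite{Ihara86}.

\subsection{The kernel of the outer action}

Let $T$ be the coordinate on $\PP^1$. Let $\pi$ be the profinite fundamental group of $\PP^1_{\Qbar}-\{0,1,\infty\}$, at the tangential base point given by Puiseux series in $T$. It is free of rank two, and $G_{\Q}$ acts on it through the coefficients of these series. All commutator subgroups are taken to be closed.

Let $\pi_N$ be the kernel of $\pi\to\pi^{\ab}/N$, and let $A_N=\pi/\pi_N\simeq\mu_N\times\mu_N$. The subgroup $\pi_N$ corresponds to the cover
\[U_N=\{x^N+y^N=1,\ xy\neq0\}\longrightarrow\PP^1-\{0,1,\infty\},\qquad T=x^N.\]
The lift $(T^{1/N},(1-T)^{1/N})$ of the base point has rational coefficients. So the action of $G_{\Q}$ on $\pi_N^{\ab}=H_1(U_{N,\Qbar},\Zhat)$ is the one given by the model $U_N$ over $\Q$. Every finite metabelian quotient of $\pi$ factors through some $\Pi_N=\pi/[\pi_N,\pi_N]$, so
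\[\pi/\pi''=\varprojlim_N\Pi_N.\]

\begin{lemma}\label{Lopen}
The group $G_{\Omega}$ acts trivially on $\pi_N^{\ab}$.
\end{lemma}

\begin{proof}
Since $\pi_N^{\ab}$ is a free $\Zhat$-module, we may use $\Qbar_\ell$-coefficients. There is an exact sequence
\[0\to W\to H_1(U_{N,\Qbar},\Qbar_\ell)\to H_1(X_{N,\Qbar},\Qbar_\ell)\to0,\]
where $W$ is a quotient of a sum of copies of $\Qbar_\ell(1)$ indexed by the cusps $X_N-U_N$. The cusps are defined over $K_{2N}$, so $G_{\Omega}$ acts trivially on both outer terms.

A character of $A_N$ occurring in $W$ is trivial on the stabilizer of some cusp, so it is not admissible. The two outer terms therefore have no character of $A_N$ in common. Since $G_{\Omega}$ commutes with $A_N$, the sequence splits as a sequence of $G_{\Omega}$-modules.
\end{proof}

\begin{theorem}\label{Tmetabelian}
The kernel of $G_{\Q}\to\Out(\pi/\pi'')$ is $G_{\mathcal{R}}$.
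\end{theorem}

\begin{proof}
By Theorem~\ref{Tmain}, we must show that the kernel is $G_\Omega$.

Let $\sigma\in G_\Omega$. It acts trivially on $A_N$, and on $\pi_N^{\ab}$ by Lemma~\ref{Lopen}. So it acts on $\Pi_N$ by $\gamma\mapsto c(\gamma)\gamma$ for a $1$-cocycle $c:A_N\to\pi_N^{\ab}$. The cellular chain complex of the Cayley graph of $A_N$ gives an exact sequence
\[0\to\pi_N^{\ab}\to\Zhat[A_N]^2\to\Zhat[A_N]\to\Zhat\to0.\]
By dimension shifting in Tate cohomology, $H^1(A_N,\pi_N^{\ab})\simeq\widehat H^{-1}(A_N,\Zhat)=0$. Thus $c$ is a coboundary, and $\sigma$ acts on $\Pi_N$ by an inner automorphism. The elements of $\pi$ which induce this automorphism form a non-empty closed set. These sets decrease as $N$ becomes more divisible, so they have a common element by compactness. Hence $\sigma$ is inner on $\pi/\pi''$.

Conversely, suppose that $\sigma\in G_\Q$ is inner on $\pi/\pi''$. It acts trivially on $\pi^{\ab}\simeq\Zhat(1)^2$, so $\sigma\in G_{\Qab}$. Let $N\geq4$. On the subquotient $H_1(X_{N,\Qbar},\Zhat)$ of $\pi/\pi''$, the element $\sigma$ acts as some $g=(\zeta,\xi)\in\mu_N\times\mu_N$. Choose $\epsilon$ with $\epsilon^N=-1$, and consider the automorphisms
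\[[x,y,z]\mapsto[y,x,z]\qquad\text{and}\qquad[x,y,z]\mapsto[z,\epsilon y,x]\]
of $X_N$. They are defined over $\Qab$, so they commute with $\sigma$ on homology. Since $X_N$ has genus at least $2$, the group $\Aut(X_{N,\Qbar})$ acts faithfully on homology. Hence both automorphisms commute with $g$. The first condition gives $\zeta=\xi$ and the second gives $\zeta=1$.

So $\sigma$ fixes all torsion points of $J_N$ for $N\geq4$. The same holds for $N=3$, because $J_3$ is a quotient of $J_6$. Thus $\sigma\in G_\Omega$.
\end{proof}

\subsection{The kernel of the adelic beta function}

Let $Z_N$ be the affine curve $x^N+y^N=1$ over $\Qbar$, and let $Y_N\subset Z_N$ be the locus $xy=0$. The complex curve $Z_N(\C)$ retracts onto the inverse image of $[0,1]$ under $x^N$. This is a graph with vertex set $Y_N$, whose edges are permuted simply transitively by $A_N$. So, as in \cite{And87}, the group $H_N=H_1(Z_N,Y_N;\Zhat)$ is a free $\Zhat[A_N]$-module generated by the edge $\beta$ on which $x$ and $y$ are real and non-negative.

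For $\sigma\in G_\Q$, write $\sigma\beta=B_{\sigma,N}\beta$. The family $B_\sigma=(B_{\sigma,N})_N$ is Anderson's adelic beta function. On $G_{\Qab}$, the map $\sigma\mapsto B_\sigma$ is a homomorphism.

\begin{corollary}\label{Cbeta}
For $\sigma\in G_{\Qab}$, we have $B_\sigma=1$ if and only if $\sigma$ fixes every radical of every element of $\Qab\cap\R$.
\end{corollary}

\begin{proof}
The element $\sigma$ commutes with $A_N$, so $B_{\sigma,N}=1$ exactly when $\sigma$ acts trivially on $H_N$. With $\Qbar_\ell$-coefficients, $H_N$ is a sum of eigenlines, one for each character of $A_N$. Each line is preserved by $G_{\Qab}$, so this representation of $G_{\Qab}$ is semisimple.

By the exact sequence of the pair $(Z_N,Y_N)$, its constituents are those of $H_1(X_{N,\Qbar},\Qbar_\ell)$, together with characters coming from the cusps. The latter are trivial on $G_{\Qab}$. Hence $B_\sigma=1$ if and only if $\sigma\in G_\Omega$, and Theorem~\ref{Tmain} completes the proof.
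\end{proof}

\begin{thebibliography}{IKY87}

\bibitem[And87]{And87}
G.~W. Anderson, \emph{Torsion points on Fermat Jacobians, roots of circular units and relative singular homology}, Duke Math. J. \textbf{54} (1987), 501--561.

\bibitem[And89]{And89}
G.~W. Anderson, \emph{The hyperadelic gamma function}, Invent. Math. \textbf{95} (1989), 63--131.

\bibitem[AI88]{AI}
G.~W. Anderson and Y.~Ihara, \emph{Pro-$l$ branched coverings of $\mathbf{P}^1$ and higher circular $l$-units}, Ann. of Math. (2) \textbf{128} (1988), 271--293.

\bibitem[Bru67]{Brumer}
A.~Brumer, \emph{On the units of algebraic number fields}, Mathematika \textbf{14} (1967), 121--124.

\bibitem[Col89]{Coleman}
R.~F. Coleman, \emph{Anderson--Ihara theory: Gauss sums and circular units}, Algebraic number theory, Adv. Stud. Pure Math., vol.~17, 1989, pp.~55--72.

\bibitem[Gra79]{Gras}
G.~Gras, \emph{Annulation du groupe des $\ell$-classes g\'en\'eralis\'ees d'une extension ab\'elienne r\'eelle de degr\'e premier \`a $\ell$}, Ann. Inst. Fourier (Grenoble) \textbf{29} (1979), 15--32.

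\bibitem[Gre81]{Greenberg}
R.~Greenberg, \emph{On the Jacobian variety of some algebraic curves}, Compositio Math. \textbf{42} (1981), 345--359.

\bibitem[Gro78]{Gross}
B.~H. Gross, \emph{On the periods of abelian integrals and a formula of Chowla and Selberg}, with an appendix by D.~E. Rohrlich, Invent. Math. \textbf{45} (1978), 193--211.

\bibitem[Iha86]{Ihara86}
Y.~Ihara, \emph{Profinite braid groups, Galois representations and complex multiplications}, Ann. of Math. (2) \textbf{123} (1986), 43--106.

\bibitem[Iha91]{IharaICM}
Y.~Ihara, \emph{Braids, Galois groups, and some arithmetic functions}, Proceedings of the International Congress of Mathematicians (Kyoto, 1990), Math. Soc. Japan, 1991, pp.~99--120.

\bibitem[IKY87]{IKY}
Y.~Ihara, M.~Kaneko, and A.~Yukinari, \emph{On some properties of the universal power series for Jacobi sums}, Galois representations and arithmetic algebraic geometry, Adv. Stud. Pure Math., vol.~12, 1987, pp.~65--86.

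\bibitem[Iwa75]{Iwasawa}
K.~Iwasawa, \emph{A note on Jacobi sums}, Symposia Mathematica, vol.~XV, Academic Press, 1975, pp.~447--459.

\bibitem[Mil05]{Milne}
J.~S. Milne, \emph{Introduction to Shimura varieties}, Harmonic analysis, the trace formula, and Shimura varieties, Clay Math. Proc., vol.~4, Amer. Math. Soc., 2005, pp.~265--378.

\bibitem[Neu99]{Neukirch}
J.~Neukirch, \emph{Algebraic number theory}, Grundlehren Math. Wiss., vol.~322, Springer, 1999.

\bibitem[Ori81]{Oriat}
B.~Oriat, \emph{Annulation de groupes de classes r\'eelles}, Nagoya Math. J. \textbf{81} (1981), 45--56.

\bibitem[Was97]{Washington}
L.~C. Washington, \emph{Introduction to cyclotomic fields}, second ed., Grad. Texts in Math., vol.~83, Springer, 1997.

\bibitem[Wei94]{Wei}
W.~Wei, \emph{Moduli fields of CM-motives applied to Hilbert's 12th problem}, preprint, 1994.

\bibitem[Weil49]{Weil49}
A.~Weil, \emph{Numbers of solutions of equations in finite fields}, Bull. Amer. Math. Soc. \textbf{55} (1949), 497--508.

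\bibitem[Weil52]{Weil52}
A.~Weil, \emph{Jacobi sums as ``Gr\"ossencharaktere''}, Trans. Amer. Math. Soc. \textbf{73} (1952), 487--495.

\bibitem[Yal26]{Yalkinoglu}
B.~Yalkinoglu, \emph{Fermat curves and explicit class field theory for real quadratic number fields}, arXiv:2611.01201, 2026.

\end{thebibliography}

\end{document}
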